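\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{url}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Int}{int}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\rs}{\textup{rs}}
\newcommand{\df}{:=}
\newcommand{\too}{\longrightarrow}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

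\numberwithin{equation}{subsection}

\begin{document}

\title[Normal subgroups over non-archimedean curves]{A Margulis--Platonov theorem over function fields of non-archimedean curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve over a complete non-archimedean field and $G$ a simply connected, absolutely almost simple $K$-group, possibly anisotropic (type $C_n$ being excluded in characteristic $2$). We prove that the normal subgroups of $G(K)$ are governed by the valuations for which $G(K)$ is bounded. If the isotropic scalar extensions of $G$ satisfy the Kneser--Tits conjecture, every non-central normal subgroup is a congruence subgroup. Without this assumption, the congruence kernel is central on $R$-trivial points. The argument patches products of conjugacy classes on the Berkovich curve and is the same for all types.
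\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background} Let $G$ be a simply connected, absolutely almost simple group over an infinite field $K$. When $G$ is isotropic, Tits \cite{Tits} proved that every non-central normal subgroup of $G(K)$ contains the subgroup $G(K)^+$ generated by the unipotent radicals of the parabolic $K$-subgroups.

When $G$ is anisotropic, the whole of $G(K)$ may be bounded for some valuation, and this creates normal subgroups. Suppose for instance that $K$ is a complete non-archimedean field and that $G$ has a reductive model $\mathcal{G}$ over the ring of integers $K^\circ$. The group $G(K)$ is bounded \cite{Prasad} and the hyperspecial subgroup $\mathcal{G}(K^\circ)$ is maximal bounded \cite{Maculan}. So they coincide, and each ideal of $K^\circ$ defines a normal subgroup of $G(K)$.

The basic question is whether, over a field with many valuations, \emph{all} normal subgroups are explained by boundedness. Over global fields this is the Margulis--Platonov conjecture \cite[\S 9.1]{PR}. Here we treat the function fields of curves over complete non-archimedean fields, such as $\Q_p(t)$.

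\subsection{Statement of the results} Let $k$ be a complete, non-trivially valued non-archimedean field, $C$ an integral normal projective $k$-curve, $K$ its function field and $X$ its Berkovich analytification. Let $G \subset \SL_\ell$ be a simply connected, absolutely almost simple $K$-group. \emph{If $k$ has characteristic $2$, we suppose throughout that $G$ is not of type $C_n$ $(n \ge 1)$.} There is no condition on the residue field or on the value group of $k$.

For $x \in X$ the field $\cM_x$ of germs of meromorphic functions is henselian for the valuation ring $\cM_x^\circ$ of holomorphic germs $a$ with $|a(x)| \le 1$ \cite[Theorems 2.1.5 and 2.3.3]{BerkovichEtale}. The \textit{anisotropic locus}
$$ \cA \df \{ x \in X : G \textup{ is anisotropic over } \cM_x \} $$
is closed and different from $X$.\footnote{Apply \cite{Poonen} to the scheme of Borel subgroups of a reductive model of $G$ over an open subset of $C$: some closed fibre has a rational point. Then use Hensel's Lemma.} It is infinite in general. Given a closed subset $S \subsetneq X$, let $\cO_S$ be the ring of the $a \in K$ lying in $\cM_x^\circ$ for all $x \in S$. The congruence subgroups
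$$ G(f) \df \{ g \in G(K) : g - 1 \in f \Mat_\ell(\cO_S) \}, \qquad 0 \neq f \in \cO_S, $$
define the \textit{$S$-topology} of $G(K)$. If $S$ is empty, the only open subgroup is $G(K)$.

Consider the following condition, which only concerns isotropic groups:
\begin{equation} \tag{KT} G(F) = G(F)^+ \textup{ for every field $F \supset K$ over which $G$ is isotropic.} \end{equation}
It is known to hold for all groups of type $B_n$, $C_n$, $G_2$, $F_4$ and $E_6$, for spin groups of quadratic forms, for special unitary groups of hermitian forms over a quadratic extension, and in type $A_{n-1}$ when $n$ is square-free or the square of a prime (see \cite{CP, Garibaldi, Gille} and \cite[\S 2]{Cesnavicius}).

\begin{theorem} \label{Thm:Main} Suppose \textup{(KT)} and let $S \subsetneq X$ be a closed subset containing $\cA$. Then every non-central subgroup of $G(K)$ whose normaliser is $S$-open is itself $S$-open.
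\end{theorem}

For example, if $\mathcal{G}$ is a reductive model of $G$ over $\cO_S$, every non-central normal subgroup of $\mathcal{G}(\cO_S)$ contains a congruence subgroup. The case $S = \cA$ is the analogue of the Margulis--Platonov conjecture:

\begin{corollary} \label{Cor:MP} Suppose \textup{(KT)}. The non-central normal subgroups of $G(K)$ form a basis of neighbourhoods of $1$ for the $\cA$-topology, and every non-central subnormal subgroup is $\cA$-open. In particular, $G(K)$ is simple modulo its centre if and only if $\cA$ is empty.
\end{corollary}

Some hypothesis is needed: by Platonov's examples of non-trivial $SK_1$ there are isotropic groups with $G(K) \neq G(K)^+$. For arbitrary $G$ the role of $G(K)^+$ is played by the normal subgroup $RG(K)$ of the points which are $R$-equivalent to $1$, that is, joined to $1$ by a rational curve defined over $K$.

\begin{theorem} \label{Thm:General} Do not suppose \textup{(KT)}.
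\begin{enumerate}
\item Let $S \subsetneq X$ be a closed subset containing $\cA$ and $N$ a non-central subgroup of $G(K)$ with $S$-open normaliser. There is an $S$-open subgroup $U$ such that $[g, y] \in N$ for all $g \in U \cap RG(K)$ and all $y \in RG(K)$ normalising $N$.
\item Every non-central normal subgroup of $G(K)$ contains $RG(K)$ if and only if $\cA$ is empty.
\end{enumerate}
\end{theorem}

When $N$ is normal, (1) says that $U \cap RG(K)$ becomes central in $RG(K)$ modulo $N$; this is what we mean by centrality of the congruence kernel. By (2), if a central division $K$-algebra $D$ acquires zero divisors over every $\cM_x$, then each non-central normal subgroup of $D^\times$ contains $R\SL_1(D)(K) = [D^\times, D^\times]$.

\begin{example} Over $\Q_7(t)$ let $D$ be the tensor product of the symbol algebras $(3, 1 - 7/t)$ and $(3, 1 - 7/(t-1))$, of degrees $2$ and $3$. They ramify at $t = 7$ and $t = 8$ respectively, so $D$ is a division algebra. The first splits where $|t| > |7|$ and the second where $|t - 1| > |7|$. Hence $\cA$ is empty and $\SL_1(D)/\mu_6$ is an abstractly simple group.
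\end{example}

\subsection{} Over a global field, Margulis proved that non-central normal subgroups of $G(K)$ have finite index, and the finite quotients were then studied type by type \cite[Chapter 9]{PR}. A proof of the full conjecture has been announced in \cite{OpenAI}. Over arbitrary fields, Rapinchuk, Segev and Seitz \cite{RSS} used valuations to show that the \emph{finite} quotients of the multiplicative group of a finite-dimensional division algebra are solvable. Neither method applies to our problem: $G(K)$ has no adelic realisation as a lattice in a locally compact group, and its proper quotients are often infinite.

The arithmetic of our fields has been explored through the field patching of Harbater, Hartmann and Krashen \cite{HHK}, carried over to Berkovich curves by Mehmeti \cite{Mehmeti}. This yields local-global principles for homogeneous spaces of rational groups. I know of no earlier description, for groups of arbitrary type, of the normal subgroups of $G(K)$ over these fields.

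\subsection{} The plan imitates the classical proofs of simplicity for groups of homeomorphisms:
\begin{enumerate}
\item write an element as a product of elements with small support;
\item show by a local argument that these belong to the given normal subgroup.
\end{enumerate}
Rational functions do not have small support. We replace ``supported on $V$'' by ``close to $1$ on an affinoid domain $W$ such that $X = V \cup W$'', and we regard $V$ as small when $G$ is isotropic over its meromorphic functions. In this case $W$ is called \textit{wide}. Step (2) then concerns families $\psi$ which are \textit{elementary}, meaning that they become products of conjugates of elements of $G(F)^+$ over each field $F$ making $G$ isotropic. Precise definitions are in paragraph \ref{par:Definitions}. With $S$ and $N$ as in Theorem \ref{Thm:General} (1), the key statement is:

\begin{theorem} \label{Thm:Continuity} Let $W$ be a wide affinoid domain and $\psi \colon B \to G$ a morphism of $K$-varieties which is elementary at $b_0 \in B(K)$. Then $\psi(b) \psi(b_0)^{-1} \in N$ for all $b \in B(K)$ close enough to $b_0$ for the $W$-topology.
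\end{theorem}

\subsection{} To show that $g$ belongs to $N$ we solve over $K$ an equation
$$ h_1 n_1 h_1^{-1} \cdots h_s n_s h_s^{-1} = g, \qquad n_i \in N. $$
Tits' theorem gives a solution on $V$ and the implicit function theorem gives one on $W$. The variety of solutions is not presented as a homogeneous space, so the usual patching does not glue them.

The substitute for a group action is the following. One may conjugate some of the factors by an element of the torus centralising their product, and tori are unirational even when they are anisotropic. These \textit{twists} are an algebraic form of Goldman's flows on character varieties \cite{Goldman}, whose infinitesimal transitivity was studied for compact groups by Pickrell and Xia \cite{PX}. We prove that, after adding enough generic factors, they span the tangent space of the variety of solutions. They can then be used like the sprays in Gromov's Oka principle \cite{Gromov}.

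\subsection{} Two questions are left open. I do not know when the central subgroup in Theorem \ref{Thm:General} (1) is trivial in the absence of (KT). Also, type $C_n$ in characteristic $2$ is excluded because the Lie algebras of the maximal tori do not span that of $G$ in this case.

\subsection{Organisation of the paper} Section \ref{sec:Notation} contains the conventions and the results quoted from the literature. In section \ref{sec:ProofMain} we derive Theorem \ref{Thm:Main} from Theorem \ref{Thm:Continuity} and from the facts proved in section \ref{sec:Preliminary}. Theorem \ref{Thm:Continuity} is proved in section \ref{sec:ProofContinuity} and Theorem \ref{Thm:General} in section \ref{sec:General}. The infinitesimal study of twists is in Appendix \ref{sec:Appendix}.

\section{Notations, reminders and definitions} \label{sec:Notation}

\subsection{Notations and conventions} We keep $k$, $C$, $K$, $X$, $G$ and $\cA$ as above. Moreover:
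\begin{itemize}
\item $\varpi \in k$ satisfies $0 < |\varpi| < 1$;
\item \smallskip $S$ is a closed set with $\cA \subset S \subsetneq X$, and $N \subset G(K)$ is a non-central subgroup with $S$-open normaliser;
\item \smallskip an \textit{affinoid} is a strictly affinoid domain $V \subset X$, possibly empty or disconnected; $\Int V$ and $\partial V$ are its topological interior and boundary;
\item \smallskip $\cO(V)^\circ$ is the unit ball of $\cO(V)$ for the supremum norm, and $\cM(V)$ is the total ring of fractions of $\cO(V)$; it is a product of fields, one for each connected component of $V$;
\item \smallskip $[g,h] = ghg^{-1}h^{-1}$; the Lie algebra of $G$ is $\g$, and the adjoint and coadjoint actions are written as products;
\item \smallskip $G^\rs$ is the open set of regular semi-simple elements; the centraliser of $g \in G^\rs$ is a maximal torus $T(g)$, with Lie algebra $\ft(g)$.
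\end{itemize}

\subsection{Reminders} \label{par:Reminders}
\begin{itemize}
\item The space $X$ is compact and connected, each point has a basis of connected affinoid neighbourhoods, and the boundary of an affinoid is finite. If $V$ is connected, $\cO(V)$ is a Dedekind domain, complete for the supremum norm, and restriction to a non-empty smaller affinoid is injective \cite{Berkovich, BGR}.

\item \smallskip By Fresnel--Matignon \cite{FM}, a finite union of affinoids is an affinoid or the whole of $X$, and the rational functions without poles on $V$ are dense in $\cO(V)$. In particular a closed subset different from $X$ has a basis of affinoid neighbourhoods.

\item \smallskip Let $X = V \cup W$ be a covering by two affinoids. Every connected component of $V$ meets $W$ and conversely, so $\cM(V)$ and $\cM(W)$ embed in $\cM(V \cap W)$. By Tate's acyclicity theorem and GAGA their intersection is $K$. For the same reason, if $D$ is a divisor of large degree supported outside $V \cap W$, the vanishing of $H^1(C, \cO(D))$ gives a surjection
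\begin{equation} \label{eq:Cousin} \Gamma(V, \cO(D)) \times \Gamma(W, \cO(D)) \too \cO(V \cap W), \quad (u, u') \longmapsto u - u'. \end{equation}

\item \smallskip Let $F \supset K$ be a field over which $G$ is isotropic. \textit{Tits' theorem} \cite{Tits} states that a subgroup of $G(F)$ normalised by $G(F)^+$ is central or contains $G(F)^+$. The group $G(F)^+$ is generated by the $F$-points of the unipotent radicals of any two opposite proper parabolic subgroups \cite[Proposition 6.2]{BorelTits}, and it equals $RG(F)$ \cite[Th\'eor\`eme 7.2]{Gille}. Thus $RG(K) \subset G(F)^+$.

\item \smallskip If a $K$-torus $T$ is split by a finite separable extension $K'$, the \textit{norm map} $\textup{R}_{K'/K} T_{K'} \to T$ is smooth and its source is open in an affine space. Likewise, for a torus over a base, split by a finite \'etale covering, the norm map is smooth and its source is open in a vector bundle.

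\item \smallskip By our restriction in characteristic $2$, no root of $G$ has zero differential. A $G$-submodule of $\g$ containing the Lie algebra of a maximal torus therefore contains all the root spaces, so \emph{the Lie algebras of the maximal tori span $\g$}. As $G(K)$ is Zariski-dense \cite[18.3]{Borel}, finitely many $K$-tori suffice. Multiplying their norm maps we get a morphism
$$ \theta \colon P \too G, $$
where $P$ is open in an affine space, $\theta(1) = 1$, $\theta$ is smooth at $1$, and $\theta(P(K)) \subset RG(K)$.
\end{itemize}

\subsection{Definitions} \label{par:Definitions}
\begin{itemize}
\item We give $\cM(V)$ the ring topology for which the sets $f \cO(V)^\circ$, $f \in \cM(V)^\times$, are a basis of neighbourhoods of $0$. It is Hausdorff. Since $1 + \varpi \cO(V)^\circ$ is a group, the units are open and inversion is continuous. So the $\cM(V)$-points of a variety carry a topology, finer than Zariski's, for which morphisms are continuous.

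By Riemann--Roch it is enough to take $f \in K^\times$. Hence restriction to a smaller affinoid is continuous, and the topology induced on $G(K)$ is the $V$-topology. We use the same name for the induced topology on the $K$-points of any variety. If $V \supset S$, it is finer than the $S$-topology.

\item \smallskip An affinoid $V$ is \textit{isotropic} if $G$ is isotropic over each factor $F$ of $\cM(V)$. We then write $G(\cM(V))^+$ for the product of the groups $G(F)^+$.

\item \smallskip An affinoid $W$ is \textit{wide} if $X = V \cup W$ for some isotropic affinoid $V$ disjoint from $S$.

\item \smallskip A morphism $\psi \colon B \to G$ is \textit{elementary} at $b_0 \in B(K)$ if, for every field $F \supset K$ over which $G$ is isotropic, the germ of $\psi$ lies in the normal subgroup of $G(\cO_{B_F, b_0})$ generated by $G(F)^+$.
\end{itemize}

\section{Proof of Theorem \ref{Thm:Main}} \label{sec:ProofMain}

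Here we take for granted Theorem \ref{Thm:Continuity} and Propositions \ref{Prop:Bounded} and \ref{Prop:Decomposition}.

\begin{proof}[Proof of Theorem \ref{Thm:Main}] Let us check that the identity of $G$ is elementary at $1$. Let $F$ make $G$ isotropic and let $F'$ be the function field of $G_F$. By (KT) and Tits' theorem, $G(F')$ is generated by the conjugates of $G(F)^+$. Applied to the generic point, this gives an identity of rational maps
$$ g = \prod_i c_i(g) s_i c_i(g)^{-1}, \qquad s_i \in G(F)^+. $$
Choose $g_0 \in G(F)$ at which all the $c_i$ are defined. Near $g = 1$ we have
$$ g = \Big( \prod_i c_i(g g_0) s_i c_i(g g_0)^{-1} \Big) g_0^{-1}, $$
and $g_0 \in G(F)^+$ by (KT), as required.

By Theorem \ref{Thm:Continuity}, $N$ is therefore $W$-open for every wide affinoid $W$. Let $U$ be the $S$-open subgroup of Proposition \ref{Prop:Decomposition}. For $g \in U$ there are wide affinoids $W_1$, $W_2$ such that $g = g_1 g_2 n$, with $n \in N$ and $g_i$ as close to $1$ as we wish for the $W_i$-topology. So we may take $g_1, g_2 \in N$, and $U \subset N$.
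\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:MP}] Apply Theorem \ref{Thm:Main} with $S = \cA$ along a subnormal chain. Conversely, by Proposition \ref{Prop:Bounded} every $\cA$-open subgroup contains a non-central normal subgroup. If $\cA$ is non-empty the $\cA$-topology is Hausdorff, so $G(K)$ has proper open subgroups.
\end{proof}

\section{Some preliminary facts} \label{sec:Preliminary}

\subsection{Implicit functions} The next lemma is a uniform version of a known property of fraction fields of henselian rings (\textit{cf.} \cite{Pop}). Varieties are embedded in affine spaces and congruences refer to coordinates.

\begin{lemma} \label{Lemma:IFT} Let $V$ be an affinoid.
\begin{enumerate}
\item The field $K$ is dense in $\cM(V)$.
\item Let $\phi \colon Y' \to Y$ be a morphism of varieties over $\cM(V)$, smooth at a point $y' \in Y'(\cM(V))$. For every $e \in K^\times$ there is $f \in K^\times$ such that, for every affinoid $W \subset V$, each point of $Y(\cM(W))$ congruent to $\phi(y')$ modulo $f \cO(W)^\circ$ is the image of a point congruent to $y'$ modulo $e \cO(W)^\circ$.
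\end{enumerate}
\end{lemma}

\begin{proof} (1) Let $a \in \cM(V)$ and $f \in K^\times$. By Riemann--Roch some rational function has the same principal parts on $V$ as $a/f$. By the density theorem of Fresnel--Matignon, $a/f \in K + \cO(V)^\circ$.

(2) We may suppose $V$ connected and, cutting $Y'$ by hyperplanes, $\phi$ \'etale at $y'$. Put $y_0 = \phi(y')$. A rational function regular at a point is continuous there uniformly in $W$: write it as a quotient of polynomials whose denominator takes the value $1$, and use that $1 + \varpi \cO(W)^\circ$ is a group. So the statement is Zariski-local and independent of the embeddings. We may then suppose that $Y' \subset Y \times \A^1$ is defined by $Q(y, z) = 0$, with $y' = (y_0, 0)$ and $Q(y_0, z) \equiv z \bmod z^2$.

Shrink $e$ so that the coefficients of $e^{-1} Q(y_0, ez) - z$ lie in $\varpi \cO(V)^\circ$. For $f$ small and $y \equiv y_0 \bmod f\cO(W)^\circ$, those of $e^{-1} Q(y, ez) - z$ lie in $\varpi \cO(W)^\circ$. The contraction principle gives a root $z \in \cO(W)^\circ$.
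\end{proof}

Let $V$ be connected and $F = \cM(V)$. It follows that smooth morphisms are open on $F$-points, and that a non-empty open set of $F$-points of a smooth connected variety is Zariski-dense.

An $S$-open subgroup of $G(K)$ contains the image under $\theta$ of a Zariski-dense subset of $P(K)$, so it is Zariski-dense. The Zariski closure of $N$ is thus normal and non-central: \emph{$N$ is Zariski-dense in $G$.}

\subsection{Weak approximation} The use of tori below goes back to Kneser and Harder \cite{Harder}.

\begin{proposition} \label{Prop:WA} Let $V$, $V'$ be disjoint affinoids, with $V$ isotropic. The closure of $G(K)$ in $G(\cM(V)) \times G(\cM(V'))$ contains $G(\cM(V))^+ \times \{ 1 \}$.
\end{proposition}

\begin{proof} This closure $H$ is an open subgroup, by Lemma \ref{Lemma:IFT} applied to $\theta$ on $V \cup V'$.

Suppose first $V$ connected and $V'$ empty, and put $F = \cM(V)$. Let $T \subset G_F$ be a maximal torus having a non-trivial cocharacter. The open subgroup $H \cap T(F)$ contains a regular element $t$. The conjugation map $G \times T \to G$ is smooth at $(1, t)$, so all the points near $t$ are $G(F)$-conjugate to regular elements of $T(F)$. One of them, $g$, lies in $G(K)$. The $K$-torus $T(g)$ has a non-trivial cocharacter $\lambda$ over $F$.

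In the source of a norm map of $T(g)$ the $K$-points are dense among the $F$-points. So $H$ contains $\lambda(a^m)$ for all $a \in F^\times$, where $m$ is the degree of the splitting extension. Let $u$ be an $F$-point of the unipotent radical of the parabolic subgroup attached to $\lambda^{\pm 1}$. Then $\lambda(a^{\pm m}) u \lambda(a^{\pm m})^{-1}$ tends to $1$ when $a$ tends to $0$, hence $u \in H$. Thus $H \supset G(F)^+$.

In general let $F$ be a factor of $\cM(V)$. The projection of $H$ to $G(F)$ is open, hence closed, so it contains $G(F)^+$ by the previous case. It normalises $H \cap G(F)$, which is open and therefore non-central. Tits' theorem concludes.
\end{proof}

\subsection{Boundedness on the anisotropic locus}

\begin{proposition} \label{Prop:Bounded} There is a non-zero $e \in \cO_\cA$ with $G(K) \subset e^{-1} \Mat_\ell(\cO_\cA)$. Every $\cA$-open subgroup of $G(K)$ contains a normal subgroup which is $\cA$-open, hence non-central.
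\end{proposition}

\begin{proof} Let $T$ be a maximal $K$-torus, $g \in T(K)$ and $x \in \cA$. The valuation $v$ of $\cM_x$ extends uniquely to a separable closure. The homomorphism $\chi \mapsto v(\chi(g))$ on the characters of $T$ is thus Galois-invariant, and it vanishes because $T$ is anisotropic over $\cM_x$. For any $g \in G(K)$, either its semi-simple part or one of its powers lies in such a $T(K)$. So the characteristic polynomial of $g$ has coefficients in $\cO_\cA$.

Let $E \subset K[G]$ be the set of functions whose values on $G(K)$ lie in $e^{-1}\cO_\cA$ for some non-zero $e \in \cO_\cA$. It is a $K$-subalgebra, integrally closed in $K[G]$ and stable under left and right translation by $G(K)$. It contains a non-constant function by the above, hence the matrix coefficients of a non-trivial representation $G \to \SL_m$. The latter is a finite morphism, so $E = K[G]$. This is the first assertion. The second follows, since all the conjugates of $G(e^2 f)$ lie in $G(f)$.
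\end{proof}

\subsection{Twists} \label{par:Twists} Let $n_1, \dots, n_s \in G(K)$. For $h \in G^s$ set
$$ \gamma_i \df h_i n_i h_i^{-1}, \qquad w(h) \df \gamma_1 \cdots \gamma_s. $$
We call $w \colon G^s \to G$ the \textit{product map} attached to the $n_i$. For $I \subset \{ 1, \dots, s\}$ let $\gamma_I$ be the product of the $\gamma_i$, $i \in I$, in increasing order, and put $q_j \df \gamma_{I \cap [1, j-1]}$. Moving the factors indexed by $I$ to the right gives
\begin{equation} \label{eq:Reorder} w(h) = \Big( \prod_{j \notin I} q_j \gamma_j q_j^{-1} \Big) \gamma_I. \end{equation}
If $\gamma_I \in G^\rs$ and $t \in T(\gamma_I)$, consider the substitution
\begin{equation} \label{eq:Twist} h_i \longmapsto t h_i \quad (i \in I), \qquad h_j \longmapsto [t, q_j^{-1}] h_j \quad (j \notin I). \end{equation}
It conjugates $q_j$ by $t$, and it fixes $\gamma_I$ and $q_j \gamma_j q_j^{-1}$ for $j \notin I$. By \eqref{eq:Reorder} it preserves $w$. It is undone by the same substitution with $t^{-1}$.

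The centralisers $T(g)$ form a torus over $G^\rs$. Fix a norm map for it, with source $\cP$, an open subset of a vector bundle over $G^\rs$. A \textit{twist} over a $K$-algebra $R$ is a substitution \eqref{eq:Twist} in which $t$ is the norm of an $R$-point of $\cP$ above $\gamma_I$.

Identify tangent spaces of $G$ with $\g$ by right translation and put $p_i \df \gamma_1 \cdots \gamma_i$. The differential of $w$ at $h$ is
\begin{equation} \label{eq:dw} dw(\xi_1, \dots, \xi_s) = \sum_i (p_{i-1} \xi_i - p_i \xi_i). \end{equation}
The derivative of \eqref{eq:Twist} at $t = 1$ in the direction $\zeta \in \ft(\gamma_I)$ is the vector $v_I(\zeta) \in \ker dw$ with components $\zeta$ for $i \in I$ and $\zeta - q_j^{-1} \zeta$ for $j \notin I$. These formulas only involve $\gamma = (\gamma_1, \dots, \gamma_s)$.

\begin{definition} Let $r \le s$ and let $I$ range over the subsets containing at least one of the last $r$ indices. The tuple $\gamma$ is \textit{$r$-flexible} if all these $\gamma_I$ lie in $G^\rs$, the map \eqref{eq:dw} is surjective, and its kernel is spanned by the corresponding vectors $v_I(\zeta)$. Over a product of fields we require this on each factor.
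\end{definition}

\begin{proposition} \label{Prop:Flexible} There is an integer $r$ with the following property. For every field $F \supset K$, every $m \ge 0$ and every $\gamma \in G(F)^m$, the points $\gamma'$ such that $(\gamma, \gamma')$ is $r$-flexible form a non-empty Zariski-open subset of $G_F^r$.
\end{proposition}

The proof is in Appendix \ref{sec:Appendix}. We fix such an $r$ and simply say \textit{flexible}.

\subsection{Decomposition into two factors}

\begin{lemma} \label{Lemma:Covering} Let $W_0$ be an affinoid with $S \subset \Int W_0$. There are disjoint affinoids $W_1 \supset W_0$ and $Z$ such that $Z$ is isotropic and both $W_1$ and $W_2 \df W_0 \cup Z$ are wide.
\end{lemma}

\begin{proof} Each $x \notin \Int W_0$ has a connected isotropic affinoid neighbourhood avoiding $S$ and the finite set $\partial W_0 \smallsetminus \{ x \}$. Take finitely many of them, $U_1, \dots, U_m$, whose interiors cover $X \smallsetminus \Int W_0$. Their boundaries do not meet $\partial W_0$. So there is a non-empty finite set $\Sigma \subset X \smallsetminus W_0$ with $\partial U_i \subset \Sigma \cup \Int W_0$ for all $i$.

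Let $V_1$ be a disjoint union of isotropic affinoid neighbourhoods of the points of $\Sigma$, disjoint from $W_0$. Let $Z \subset \Int V_1$ be an affinoid neighbourhood of $\Sigma$, and $W_1$ an affinoid containing $X \smallsetminus \Int V_1$ and disjoint from $Z$. Then $W_1$ is wide.

The compact set $E = X \smallsetminus (\Int W_0 \cup \Int Z)$ meets none of the $\partial U_i$, so $E \cap U_i$ is open and closed in $E$. Hence $E$ is a disjoint union of compact sets $E_i \subset \Int U_i$. Choose pairwise disjoint affinoids, the $i$-th lying between $E_i$ and $U_i$. Their union is isotropic and disjoint from $S$, and together with $W_2$ it covers $X$.
\end{proof}

\begin{proposition} \label{Prop:Decomposition} There is an $S$-open subgroup $U$ normalising $N$ with the following property. Let $g \in U$ and suppose that $g \in RG(K)$ or that \textup{(KT)} holds. Then there are wide affinoids $W_1$, $W_2$ such that $g = g_1 g_2 n$, where $n \in N$ and $g_i \in G(K)$ can be taken arbitrarily close to $1$ for the $W_i$-topology.
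\end{proposition}

\begin{proof} We first find $U$ such that every $g \in U$ lies in the closure of $N \cap RG(K)$ in $G(\cM(W_0))$, for some affinoid neighbourhood $W_0$ of $S$ depending on $g$. If $S$ is empty, take $U = G(K)$ and $W_0 = \emptyset$.

Otherwise, by Proposition \ref{Prop:Flexible} with $m = 0$ and the density of $N$, some $r$-tuple in $N$ has a product map $w$ smooth at $1$. The morphism
$$ \omega \colon P^r \too G, \qquad \omega(a) \df w(\theta(a_1), \dots, \theta(a_r)) \, w(1)^{-1}, $$
is smooth at $1$ and sends $K$-points into $RG(K)$. There is $e \in K^\times$ such that, for a $K$-point $a \equiv 1 \bmod e\cO_S$, the $\theta(a_i)$ normalise $N$; then $\omega(a) \in N$.

Apply Lemma \ref{Lemma:IFT} (2) to $\omega$ and $e$ on a fixed affinoid neighbourhood $V$ of $S$. We may take the resulting $f$ in $\cO_S$. Let $U$ be the intersection of $G(\varpi f)$ with the normaliser of $N$. For $g \in U$ the entries of $(g-1)/f$ have absolute value $< 1$ on $S$, hence on an affinoid neighbourhood $W_0 \subset V$ of $S$. So $g = \omega(a)$ with $a \equiv 1 \bmod e\cO(W_0)^\circ$, and it remains to approximate $a$ by $K$-points.

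Now take $W_1$, $Z$, $W_2$ as in Lemma \ref{Lemma:Covering}. Choose $n \in N \cap RG(K)$ such that $g' = gn^{-1}$ is close to $1$ in $G(\cM(W_0))$. Under either assumption, $g' \in G(\cM(Z))^+$. By Proposition \ref{Prop:WA} there is $g_1 \in G(K)$ close to $g'$ on $Z$ and close to $1$ on $W_1$, hence on $W_0$. Then $g_2 = g_1^{-1} g'$ is close to $1$ on $W_0 \cup Z$.
\end{proof}

\section{Proof of Theorem \ref{Thm:Continuity}} \label{sec:ProofContinuity}

Write $X = V \cup W$ with $V$ isotropic and disjoint from $S$, and put $L \df \cM(V \cap W)$.

\subsection{} Let $F$ be a factor of $\cM(V)$. The germ of $\psi$ at $b_0$ is a product of terms $c s c^{-1}$ with $s \in G(F)^+$. As $G(F)^+$ is normal in $G(F)$, we may suppose $c(b_0) = 1$. By Tits' theorem each $s$ is a product of $G(F)^+$-conjugates of elements of $N$. Therefore
$$ \psi = \prod_i c_i n_i c_i^{-1}, \qquad n_i \in N, \quad c_i \in G(\cO_{B_F, b_0}), \quad c_i(b_0) \in G(F)^+. $$
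Consider the product map
$$ (h, h') \longmapsto \Big(\prod_i h_i n_i h_i^{-1} \Big) \Big(\prod_i h'_i n_i h_i'^{-1} \Big)^{-1}. $$
Multiply these maps, in separate variables, over all the factors $F$, and extend each $c_i$ by $1$ on the other factors. We obtain a product map $v \colon G^m \times G^m \to G$ attached to elements of $N$, and a germ $c$ at $b_0$, defined over $\cM(V)$ and with values in $G^m$, such that
\begin{equation} \label{eq:v} v(h, h) = 1, \qquad v(c(b), c_0) = \psi(b) \psi(b_0)^{-1}. \end{equation}
Here $c_0 \df c(b_0)$ has its components in $G(\cM(V))^+$.

By Proposition \ref{Prop:Flexible} and the Zariski-density of $N$, we can choose $r$ further elements of $N$ satisfying two conditions. First, their product map $w_0$ is smooth at $1$. Second, for the product map
$$ w(h, h', h'') \df v(h, h') w_0(h'') $$
on $Y \df G^{2m + r}$, the tuple $\gamma$ associated with $o \df (c_0, c_0, 1)$ is flexible over $\cM(V)$, hence over $L$. We shall use the following gluing statement.

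\begin{lemma} \label{Lemma:Patching} There is a neighbourhood $\Omega$ of $o$ in $Y(L)$ with the following property. Let $g \in G(K)$, and let $h_V \in Y(\cM(V))$ and $h_W \in Y(\cM(W))$ be solutions of $w(h) = g$ lying in $\Omega$. Then $h_W$ is in the closure, in $Y(\cM(W))$, of the set of solutions in $Y(K)$.
\end{lemma}

\subsection{} Let us deduce Theorem \ref{Thm:Continuity}. Choose an affinoid $W'$ with $S \subset W' \subset X \smallsetminus V$, and an open subgroup $H \subset G(\cM(W'))$ whose $K$-points normalise $N$. By Proposition \ref{Prop:WA} there is $c' \in G(K)^m$, with components in $H$, as close to $c_0$ in $G(\cM(V))^m$ as we wish. Fix it so that $(c', c', 1)$ is interior to $\Omega$.

For $b \in B(K)$ put $g \df \psi(b) \psi(b_0)^{-1} w_0(1)$, and let $b$ tend to $b_0$ for the $W$-topology. Then $c$ is defined at $b$ over $L$, hence over $\cM(V)$, and $c(b)$ tends to $c_0$ in $G(L)^m$. By Lemma \ref{Lemma:IFT} we can also write $g = w_0(h'')$ with $h''$ tending to $1$ in $G(\cM(W))^r$. By \eqref{eq:v},
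$$ h_V \df (c(b), c_0, 1) \qquad \textup{and} \qquad h_W \df (c', c', h'') $$
are solutions of $w(h) = g$. For $b$ close enough to $b_0$ they lie in $\Omega$, and the components of $h_W$ restrict to elements of $H$.

Lemma \ref{Lemma:Patching} gives a solution in $Y(K)$ with components in $H$. These normalise $N$, so $g \in N$. As $w_0(1) \in N$, we get $\psi(b) \psi(b_0)^{-1} \in N$.

\subsection{} It remains to prove Lemma \ref{Lemma:Patching}. We view $o$ as a finite family of points of $Y$, one for each factor of $L$.

For each subset $I$ occurring in the definition of flexibility, pull back by $\gamma_I$ the vector bundle containing $\cP$. Trivialise it on a Zariski neighbourhood of $o$, and translate the coordinates so that the unit section is $0$. Composing the corresponding twists gives a $K$-rational map
$$ \sigma \colon Y \times \A^M \dashrightarrow Y, \qquad \sigma(h, 0) = h, \quad w(\sigma(h, a)) = w(h), $$
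defined at $(o, 0)$. By flexibility, its derivative in $a$ at that point maps onto $\ker dw$. Restricting to a general $K$-linear subspace of $\A^M$, we may suppose that it is an isomorphism onto $\ker dw$.

Embed $Y$ in an affine space and choose a general $K$-linear projection $p \colon Y \to \A^M$. Then $(w, p)$ is \'etale at $o$, and the derivative $J$ of $a \mapsto p\sigma(o, a)$ at $0$ is invertible over $L$. The diagonal of an \'etale morphism is open, so $(w, p)$ is injective on a neighbourhood $\Omega_0$ of $o$ in $Y(L)$.

Write $p\sigma = Q_1/Q$, with $Q_1$, $Q$ polynomial and $Q(o, 0)$ invertible, and with all the twists composing $\sigma$ defined where $Q$ is invertible. Set
$$ \Phi(h, h'; a, a') \df Q(o, 0)^{-2} J^{-1} \big( Q_1(h, a) Q(h', a') - Q_1(h', a') Q(h, a) \big). $$
This is a polynomial map of the form
$$ \Phi = a - a' + \sum_\alpha \phi_\alpha(h, h') \, (a, a')^\alpha, \qquad \phi_\alpha(o, o) = 0 \ \textup{ for } |\alpha| \le 1. $$

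\begin{claim} For a suitable $\Omega$ there are $a \in \cM(V)^M$ and $a' \in \cM(W)^M$ such that $\sigma(h_V, a) = \sigma(h_W, a')$ in $Y(L)$.
\end{claim}

\begin{proof}[Proof of the Claim] Put $A = \cO(V \cap W)$. Give the two spaces on the left of \eqref{eq:Cousin} Banach norms dominating the supremum norm on $V \cap W$. By the open mapping theorem there is $\epsilon > 0$ such that each $z \in A$ can be written $u - u'$ with $\| u \|, \| u' \| \le \| z \| / \epsilon$. Fix $\delta \in k^\times$ with $|\delta| < \epsilon$.

Choose $f \in K^\times$ close enough to $0$ in $L$, and then $\Omega$ small enough, so that for all $h, h' \in \Omega$:
\begin{itemize}
\item $Q(h, a)$ is invertible and $\sigma(h, a) \in \Omega_0$ whenever $a \in (f A^\circ)^M$;
\item $f^{|\alpha| - 1} \phi_\alpha(h, h') \in (\delta A^\circ)^M$ for every $\alpha$.
\end{itemize}
For the second condition, note that it holds at $(o, o)$ when $f$ is small, and that it is open in $(h, h')$ once $f$ is fixed.

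With $a = fu$ and $a' = fu'$, the equation $\Phi(h_V, h_W; a, a') = 0$ becomes
$$ u - u' + R(u, u') = 0, $$
where $R$ is a polynomial map with coefficients in $\delta A^\circ$. On the unit ball $R$ is bounded by $|\delta|$ and $|\delta|$-Lipschitz. We solve it by successive approximation, as in \cite{HHK, Mehmeti}, starting from $(0,0)$. An error of norm $\eta \le |\delta|$ is cancelled in the linear part by a correction of norm $\le \eta/\epsilon < 1$, which leaves an error of norm $\le \eta |\delta| / \epsilon$. The process converges to a solution in the unit ball of $\Gamma(V, \cO(D))^M \times \Gamma(W, \cO(D))^M$.

The points $\sigma(h_V, a)$ and $\sigma(h_W, a')$ lie in $\Omega_0$ and have the same images under $w$ and $p$. So they are equal.
\end{proof}

The common point has coordinates in $\cM(V) \cap \cM(W) = K$. It is a solution of $w(h) = g$, and $h_W$ is obtained from it by finitely many twists over $\cM(W)$.

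It now suffices to see that the closure of the set of $K$-rational solutions in $Y(\cM(W))$ is stable under twists. Let $h$ be in this closure, and let $z$ be an $\cM(W)$-point of $\cP$ above $\gamma_I(h)$. Trivialise the vector bundle near $\gamma_I(h)$. As $K$ is dense in $\cM(W)$, the pair $(h, z)$ is a limit of $K$-rational pairs whose first term is a solution. Their twists are $K$-rational solutions, and they tend to the twist of $h$ by $z$. This proves Lemma \ref{Lemma:Patching} and Theorem \ref{Thm:Continuity}. \qed

\section{Proof of Theorem \ref{Thm:General}} \label{sec:General}

\subsection{Centrality} Let $y \in RG(K)$ normalise $N$. Then $y \in G(F)^+$ whenever $G_F$ is isotropic, so $g \mapsto g y g^{-1}$ is elementary at $1$. By Theorem \ref{Thm:Continuity}, for each wide $W$ we have $[g, y] \in N$ when $g$ is close to $1$ for the $W$-topology. Such a $g$ also normalises $N$, because $W \supset S$.

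Take $U$ as in Proposition \ref{Prop:Decomposition}; it does not depend on $y$. Every $g \in U \cap RG(K)$ is then a product $g_1 g_2 n$ of elements which normalise $N$ and commute with $y$ modulo $N$. This proves (1).

\subsection{Rational curves} The following lemma comes from the proof of the homotopy invariance of Whitehead groups in \cite{Gille}.

\begin{lemma} \label{Lemma:Curves} Let $B \subset \A^1_K$ be an open subset containing $0$, and $\pi \colon B \to G$ a morphism with $\pi(0) = 1$. Then $\pi$ is elementary at every point of $B(K)$.
\end{lemma}

\begin{proof} Let $F$ make $G$ isotropic and let $\Lambda = F[\tau, 1/q]$ be the ring of $B_F$. Let $U^\pm$ be the unipotent radicals of two opposite minimal parabolic subgroups of $G_F$; they are conjugate under $G(F)$. We use two results:
\begin{itemize}
\item if $E$ is the completion of $F(\tau)$ at a closed point, then $G(E) = G(E)^+ G(E^\circ)$ \cite[Lemme 4.5]{Gille};
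\item the group $G(F[\tau])$ is generated by $G(F)$ and $U^+(F[\tau])$ \cite[Corollary 3.6]{Margaux}.
\end{itemize}
The ring $\Lambda$ is dense in the product of the completions at the zeros of $q$, and the $U^\pm$ are affine spaces. By the first result there is $e$ in the group generated by the $U^\pm(\Lambda)$ such that $e^{-1} \pi \in G(F[\tau])$. By the second, $\pi = \pi_1 g$, with $g \in G(F)$ and $\pi_1$ a product of $G(F)$-conjugates of elements of $U^+(\Lambda)$. Evaluating at $0$ shows $g \in G(F)^+$.

Let $\lambda$ be a cocharacter contracting $U^+$ and put $s = \lambda(\varpi)$. Then $s \in RG(F) = G(F)^+$, and $u \mapsto [u, s]$ is an automorphism of the variety $U^+$ \cite[9.3]{Borel}. So $U^+(\Lambda)$ lies in the normal subgroup of $G(\Lambda)$ generated by $G(F)^+$, and so does $\pi$.
\end{proof}

\subsection{End of the proof} Suppose $\cA$ empty, take $S = \emptyset$, and let $N$ be a non-central normal subgroup. Let $\pi$ be as in Lemma \ref{Lemma:Curves} and defined at $1$. Lemma \ref{Lemma:Covering} with $W_0 = \emptyset$ gives two \emph{disjoint} wide affinoids $W_1$ and $W_2$. By Lemma \ref{Lemma:IFT} (1) there is $a \in K$ arbitrarily close to $0$ for the $W_1$-topology and to $1$ for the $W_2$-topology. By Theorem \ref{Thm:Continuity}, both $\pi(a)$ and $\pi(a) \pi(1)^{-1}$ lie in $N$. Hence $\pi(1) \in N$, that is, $RG(K) \subset N$.

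If $\cA$ is non-empty, Proposition \ref{Prop:Bounded} shows that the non-central normal subgroups have trivial intersection, whereas $RG(K) \neq 1$. This proves (2). \qed

\appendix

\section{Twists span the tangent space} \label{sec:Appendix}

We prove Proposition \ref{Prop:Flexible}. On the open set where the relevant $\gamma_I$ are regular semi-simple, flexibility is the surjectivity of maps of vector bundles. It is therefore an open condition, and it is enough to check it for generic $\gamma'$. We work over an algebraically closed field of infinite transcendence degree over $F$.

\subsection{Duality} For $u = (u_1, \dots, u_s) \in (\g^\vee)^s$ put $u_I \df \sum_{i \in I} q_i u_i$. Thus $(u_I, \gamma_I)$ is the ordered product of the $(u_i, \gamma_i)$, $i \in I$, in $\g^\vee \rtimes G$. Call $u$ \textit{admissible} if $u_I$ vanishes on $\ft(\gamma_I)$ for all the subsets $I$ under consideration. Call it \textit{trivial} if $u_i = \gamma_i \nu - \nu$ for all $i$ and some $\nu \in \g^\vee$. Trivial tuples are admissible.

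\begin{lemma} \label{Lemma:Duality} If every admissible tuple is trivial, the vectors $v_I(\zeta)$ span $\ker dw$. If the $\gamma_i$ have no common non-zero fixed vector in $\g^\vee$, then $dw$ is surjective.
\end{lemma}

\begin{proof} To a linear form $\lambda = (\lambda_1, \dots, \lambda_s)$ on $\g^s$ attach $\mu_i \df \lambda_1 + \cdots + \lambda_i$ and $u_i \df \gamma_i \mu_i - \mu_{i-1}$. The map $\lambda \mapsto u$ is a linear bijection.

The difference $q_{i+1} \mu_i - q_i \mu_{i-1}$ equals $q_i u_i$ if $i \in I$, and $q_i \lambda_i$ otherwise. Summing over $i$ gives $\gamma_I \mu_s = u_I + \sum_{j \notin I} q_j \lambda_j$. As $\gamma_I$ fixes every $\zeta \in \ft(\gamma_I)$,
$$ \lambda(v_I(\zeta)) = \Big( \mu_s - \sum_{j \notin I} q_j \lambda_j \Big)(\zeta) = u_I(\zeta). $$
So admissible tuples correspond to the forms killing all the $v_I(\zeta)$.

For $\lambda = \nu \circ dw$, formula \eqref{eq:dw} gives $\mu_i = \nu - p_i^{-1} \nu$, hence $u_i = \gamma_i \nu - \nu$. So trivial tuples correspond to the forms killing $\ker dw$, and $\nu \circ dw = 0$ if and only if all the $\gamma_i$ fix $\nu$.
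\end{proof}

\subsection{A fixed point lemma} The group $\g^\vee \rtimes G$ acts on $\g^\vee$ by affine transformations.

\begin{lemma} \label{Lemma:FixedPoint} The group $G$ fixes no non-zero vector of $\g^\vee$. A reduced closed subgroup $H \subset \g^\vee \rtimes G$ mapping bijectively onto $G$ has a fixed point in $\g^\vee$.
\end{lemma}

\begin{proof} Let $T$ be a maximal torus. For a simple root $\alpha$, let $x_\alpha$ parametrise its root group and let $H_\alpha$ be the differential of its coroot. Since $G$ is simply connected, the $H_\alpha$ form a basis of the Lie algebra of $T$. If $\nu \in \g^\vee$ is fixed by $T$, then
\begin{equation} \label{eq:Coadjoint} x_\alpha(z) \nu - \nu = z \, \nu(H_\alpha) \, e_\alpha, \end{equation}
where $e_\alpha$ is a suitable generator of the line of weight $\alpha$ in $\g^\vee$. This proves the first assertion.

Write the points of $H$ as $(u(g), g)$. The reduced inverse image of $T$ in $H$ is a torus, so it has a fixed point. After a translation we may suppose $u = 0$ on $T$. Then $\phi(z) \df u(x_\alpha(z))$ satisfies $\phi(\alpha(t) z) = t \phi(z)$ for $t \in T$. The weights of $\g^\vee$ that are trivial on $\ker \alpha$ are $0$ and $\pm \alpha$. So for $z \neq 0$,
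$$ \phi(z) = z v_+ + v_0 + z^{-1} v_-, $$
with $v_+$, $v_0$, $v_-$ of weights $\alpha$, $0$, $-\alpha$. The graph of $\phi$ is the inverse image of the root group, an irreducible closed curve through the identity. Hence $v_0 = v_- = 0$.

By \eqref{eq:Coadjoint} we can now choose a $T$-fixed $\nu$ which is fixed by the inverse images of all the simple root groups. For each simple $\alpha$, consider the inverse image in $H$ of the corresponding Levi subgroup of semi-simple rank one. One of its Borel subgroups fixes $\nu$, so the orbit of $\nu$ is complete, hence a point. These groups generate $H$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Flexible}} Put $d = \dim G$ and let $y_1, y_2, \dots$ be independent generic points of $G$ over $F$. We consider the tuples $(\gamma_1, \dots, \gamma_m, y_1, \dots, y_r)$ with $r \ge d$.

By the first part of Lemma \ref{Lemma:FixedPoint}, each new generic point strictly shrinks the common fixed space in $\g^\vee$ as long as it is non-zero. So $y_1, \dots, y_d$ have no common non-zero fixed vector. Likewise, since the Lie algebras of the maximal tori span $\g$, those of the centralisers of any $d$ independent generic points already do. By Lemma \ref{Lemma:Duality} it remains to show that admissible tuples are trivial for a suitable $r$.

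\begin{claim} An admissible tuple vanishing at $d$ of the generic entries is zero.
\end{claim}

\begin{proof}[Proof of the Claim] Let $y$ be one of these entries, $g$ an entry not among them, and $u_g$ the component of $u$ at $g$. Whichever of $g$ and $y$ comes first, admissibility for this pair says that $u_g$ vanishes on $\ft(gy)$. The $d$ products $gy$ are independent generic points, so $u_g = 0$.
\end{proof}

Suppose first $m = 0$, and let $\mathcal{U}_r$ be the space of admissible tuples. By the Claim the restriction $\mathcal{U}_{r+1} \to \mathcal{U}_r$ is injective. So it is bijective from some $r$ on, and this $r$ depends only on $G$. Fix it. An element of $\mathcal{U}_r$ then extends to an infinite sequence $(u_i)$ such that $u_I$ vanishes on $\ft(y_I)$ for every non-empty finite $I$.

Let $H_j \subset \g^\vee \rtimes G$ be the Zariski closure of the set of the $(u_I, y_I)$ with $\min I \ge j$. These closed sets decrease, so they equal a fixed $H$ for $j \ge j_0$. If $\min I \ge j_0$, taking $j > \max I$ shows $(u_I, y_I) H \subset H$. Thus $H$ is a non-empty closed subset stable under products, that is, a subgroup. Its image in $G$ is closed and contains infinitely many independent generic points, so it is $G$.

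Above $G^\rs$ the condition that $u$ vanish on $\ft(g)$ is closed. It therefore holds for all $(u, g) \in H$ with $g \in G^\rs$. If $(v, 1) \in H$, comparing $(u, g)$ with $(u + v, g)$ shows that $v$ vanishes on every $\ft(g)$, so $v = 0$. By Lemma \ref{Lemma:FixedPoint} the group $H$ fixes a point $-\nu$, which means $u_i = y_i \nu - \nu$ for $i \ge j_0$. By the Claim this holds for all $i$.

Finally let $m$ be arbitrary. Given an admissible tuple, the case $m = 0$ allows us to subtract a trivial tuple so that the last $r$ components vanish. The difference is zero by the Claim. \qed

\end{document}
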